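\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\epsilon}
\newcommand{\Al}{\mathfrak A}
\newcommand{\D}{\mathcal D}
\newcommand{\Lx}{\mathcal L}
\newcommand{\Rm}{\mathcal R}
\newcommand{\U}{\mathcal U}
\newcommand{\TI}{\mathcal T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\par\bigskip\noindent{\it #1}\par\nopagebreak\smallskip\noindent}

\begin{document}
\begin{center}
{\large\bf A CONVERGENT STRONG COUPLING NORMAL FORM\\ FOR THE HUBBARD CHAIN}
\end{center}
\begin{center}
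Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Consider on a ring of $L$ sites the Hubbard Hamiltonian $H(\ep)=D+\ep K$,
$\ep=-t/U$, where $D$ counts the doubly occupied sites and $K$ is the hopping
operator. Then the $t/U$ expansion, which conjugates $H(\ep)$ to an operator
commuting with $D$, converges in a disc independent of $L$, in a norm of
exponentially decaying interactions. Its sum continues analytically along the
whole real axis, with bounds independent of $L$. Hence for every $U\neq0$ the
chain has an exactly conserved, exponentially local doublon number with integer
spectrum. For every $U>0$ the lowest band at half filling is exactly a spin
chain with exponentially decaying interactions, and the one-particle and pair
correlations of the ground state decay exponentially.
\end{abstract}

\section{Introduction and statement of the results}

Consider on the ring $\Lambda=\Z/L\Z$, $L\geq3$, the fermion operators
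$c_{j\sigma}$, $\sigma=\uparrow,\downarrow$. Set
$n_{j\sigma}:=c^*_{j\sigma}c_{j\sigma}$, $n_j:=n_{j\uparrow}+n_{j\downarrow}$,
$N:=\sum_jn_j$ and
$k_{ij}:=\sum_\sigma(c^*_{i\sigma}c_{j\sigma}+c^*_{j\sigma}c_{i\sigma})$.
The Hubbard Hamiltonian with hopping $t$ and coupling $U\neq0$, divided by $U$, is
\begin{equation}\label{H}
H(\ep):=D+\ep K,\qquad D:=\sum_{j\in\Lambda}n_{j\uparrow}n_{j\downarrow},\qquad
K:=\sum_{j\in\Lambda}k_{j,j+1},\qquad \ep=-t/U .
\end{equation}
The spectrum of $D$ consists of integers, so that no small denominators occur in
perturbation theory. One has the following classical statement
(\cite{HL}, \cite{Ta}, \cite{MGY}):

\smallskip\noindent
{\it There is a formal power series $W(\ep)=1+O(\ep)$ such that
\begin{equation}\label{NF}
Z(\ep):=W(\ep)^{-1}H(\ep)W(\ep)=D+\sum_{p\geq1}Z_p\ep^p,\qquad [D,Z_p]=0,
\end{equation}
and each $Z_p$ is a sum of terms involving at most $p+1$ consecutive sites.}

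\smallskip\noindent
The {\it normal form} \eqref{NF} is known as the $t/U$, or Schrieffer--Wolff,
expansion. Its second order gives the Heisenberg and $t$-$J$ models. It is unique
once we require
\begin{equation}\label{gauge}
\la W^{-1}W'\ra=0,\qquad \la X\ra:=\frac1{2\pi}\int_0^{2\pi}e^{isD}Xe^{-isD}\,ds .
\end{equation}

For fixed $L$ these series are summed by analytic perturbation theory
(\cite{Ka}, Ch.~II, \S4.2). If $|\ep|<1/(2\|K\|)$, let $P_m(\ep)$, $m=0,\dots,L$,
be the spectral projection of $H(\ep)$ for the disc $|z-m|<1/2$. Its range is the
$m$-th {\it Hubbard band}. Define
\begin{equation}\label{Kato}
\D:=\sum_m mP_m,\qquad A:=\sum_mP_m'P_m,\qquad W'=AW,\quad W(0)=1 .
\end{equation}
Then $P_m'=[A,P_m]$ and $P_mAP_m=0$, whence \eqref{NF}, \eqref{gauge} and
\begin{equation}\label{U1}
\D(\ep)=W(\ep)DW(\ep)^{-1},\qquad[\D(\ep),H(\ep)]=0,\qquad e^{2\pi i\D(\ep)}=1 .
\end{equation}
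We call $\D(\ep)$ the {\it dressed doublon number}. By Rellich's theorem
(\cite{Ka}, Ch.~II, Theorem 6.1) the $P_m$ continue holomorphically to some
neighbourhood of $\R$, depending on $L$, and are orthogonal projections for real $\ep$.

None of this is uniform in $L$. The norm $\|K\|$ is of order $L$, and for
$|\ep|\gg1/L$ nothing keeps the bands apart. The estimates known uniformly in the
volume concern truncations of \eqref{NF}: see Datta, Fern\'andez and Fr\"ohlich
\cite{DFF}, Bravyi, DiVincenzo and Loss \cite{BDL} and, for a recent application,
\cite{Mi}. By truncating at an order depending on $\ep$, Abanin, De Roeck, Ho and
Huveneers \cite{ADHH} obtained for small $\ep$, in any dimension, a local remainder
of size $\exp(-c|\ep|^{-1}|\log|\ep||^{-3})$, and hence an approximate conservation
law. One does not expect convergence for a general lattice system; see \cite{LM}
for a numerical study. The possibility that the approximate law becomes exact in
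integrable chains is discussed by Else, Fendley, Kemp and Nayak \cite{EFKN}. For
the Hubbard model Carmelo, \"Ostlund and Sampaio \cite{COS} proposed that
\eqref{U1} be regarded as a hidden $U(1)$ symmetry, present for all $U\ne0$. Their
argument gives no estimate on the locality of its generator, and without one
\eqref{U1} says nothing about the thermodynamic limit.

We show that for the chain \eqref{H} the normal form converges uniformly with
respect to $L$, in all bands at once, and that $\D$, $A$ and $Z$ are exponentially
local at {\it every} real coupling.

Let $\Al_I$ be the algebra generated by the $c_{j\sigma},c^*_{j\sigma}$, $j\in I$,
and let $\tau_j$ be the translation by $j$. An operator is {\it even} if it is a
polynomial with terms of even degree only in these generators. On the space $\TI$
of the even, translation invariant operators introduce, for $\kappa>0$, the norm
\begin{equation}\label{norm}
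\|X\|_\kappa:=\inf\Big\{\sum_{\ell=1}^Le^{\kappa\ell}\|x_\ell\|\ :\
X=\sum_{j\in\Lambda}\sum_{\ell=1}^L\tau_j(x_\ell),\
x_\ell\in\Al_{[1,\ell]}\text{ even}\Big\},
\end{equation}
where $\|\cdot\|$ is the operator norm. Let $E_j$ be the trace preserving
conditional expectation onto the operators not involving the site $j$. It deletes
the Majorana monomials which involve $j$. The $E_j$ commute and have norm $1$. For
$1\le\ell\leq L/2$ the part of $X$ extending exactly from $1$ to $\ell$ is
\[
X^{(\ell)}:=(1-E_1)(1-E_\ell)\prod_{j\notin[1,\ell]}E_j\,X .
\]
We also denote by $X^{(0)}$ the normalized trace of $X/L$.

\begin{theorem}\label{main}
Let $\ep_0>0$ be arbitrary. There are $\eta,\kappa,C>0$, independent of $L$, such
that the following holds in the rectangle
$\Omega:=\{|\re\ep|<\ep_0,\ |\im\ep|<\eta\}$.
\begin{enumerate}
\item The projections $P_m(\ep)$ and the operators $W(\ep)^{\pm1}$ are
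holomorphic in $\Omega$.
\item For all $\ep\in\Omega$,
\begin{equation}\label{bound}
\|\D(\ep)\|_\kappa+\|A(\ep)\|_\kappa+\|Z(\ep)\|_\kappa\leq C .
\end{equation}
In particular $\|Z_p\|_\kappa\leq C(\ep^*)^{-p}$ with $\ep^*:=\min(\ep_0,\eta)$,
and the normal form \eqref{NF} converges for $|\ep|<\ep^*$, uniformly with
respect to $L$.
\item Let $X$ be any of $\D,A,Z$. For each $\ell\geq0$, $X(\ep)^{(\ell)}$
converges as $L\to\infty$, locally uniformly in $\Omega$, to a holomorphic
function of norm at most $Ce^{-\kappa\ell/2}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{mott}
Let $\ep\in\R$. There are $C,\gamma>0$, independent of $L$, with the following
property. Let $\psi$ be a unit vector with $N\psi=L\psi$ and $P_0(\ep)\psi=\psi$.
If $X\in\Al_{\{x\}}$, $Y\in\Al_{\{y\}}$ and $[N,Y]=qY$ with $q\in\Z\setminus\{0\}$, then
\begin{equation}\label{decay}
|\la\psi,XY\psi\ra|\leq C\|X\|\,\|Y\|\,e^{-\gamma\dist(x,y)} .
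\end{equation}
For $L$ even, $t\ne0$ and any $U>0$ this applies to the ground state at half filling.
\end{theorem}

\noindent{\bf Remarks}
\begin{enumerate}
\item For real $\ep$ the operator $W(\ep)$ is unitary, and by \eqref{bound} it is a
finite time evolution generated by an exponentially decaying interaction. Thus the
hidden symmetry of \cite{COS} is, in one dimension, a quasi-local one for every
$U\neq0$, and the remainder of \cite{ADHH} can be removed altogether.
\item The subspace where all sites are singly occupied is invariant under
$Z(\ep)$. Compress the local terms of $Z(\ep)$ to it. One finds that, for every
$U>0$, the lowest band at half filling is unitarily equivalent to a rotation
invariant spin $\frac12$ chain with exponentially decaying interactions. Its
expansion starts with $4\ep^2\sum_j({\bf S}_j\cdot{\bf S}_{j+1}-\frac14)$.
\item The estimate \eqref{decay} covers the correlations
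$c^*_{x\sigma}c_{y\sigma}$ and
$c^*_{x\uparrow}c^*_{x\downarrow}c_{y\downarrow}c_{y\uparrow}$. Insulating behaviour
for all $U>0$ was deduced from the Bethe ansatz by Lieb and Wu \cite{LW}, and a
correlation length was computed in the same way by Stafford and Millis \cite{SM}.
For large $U$ a charge gap has recently been proved on arbitrary graphs \cite{Gap}.
We know of no earlier proof of \eqref{decay} for all $U>0$. No Bethe eigenvector is
used below.
\item Other normalizations than \eqref{gauge} change $Z$ by a formal conjugation
commuting with $D$, and we make no claim on their convergence. The operators $P_m$
and $\D$ do not depend on this choice. Our constants are not uniform as $U\to0$.
\item In classical mechanics analytic integrability implies the convergence of the
Birkhoff normalization (Ito \cite{It}, Zung \cite{Zu}). We borrow the plan of
\cite{Zu}, which is to construct first a periodic flow by means of a period
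integral. Here the integrand is the logarithmic derivative of Shastry's transfer
matrix \cite{Sh1,Sh2}. The use of an asymptotic inversion of the transfer matrix to
obtain quasi-local charges is due to Ilievski, Medenjak and Prosen \cite{IMP}, who
treat the Heisenberg chain in Hilbert--Schmidt norm. The operator norm estimate we
need is Proposition \ref{forget}. It is a forgetfulness property in the sense of
Kretschmann and Werner \cite{KW}.
\end{enumerate}

\section{Proof of the results}

We proceed in four steps, and collect in a fifth one the lemmas quoted on the way.
Constants may depend on $\ep_0$ but never on $L$. The numbers $\eta$ and $\kappa$
will be decreased finitely many times.

\step{1. The formal normal form}
Write $K=K_{-1}+K_0+K_1$ with $[D,K_q]=qK_q$. Each $K_q$ is a sum of nearest
neighbour terms. Put $B:=W^{-1}W'=\sum_pB_p\ep^p$ and $F:=W^{-1}KW=\sum_pF_p\ep^p$.
Then $F'=[F,B]$ and $Z'=F+[Z,B]$. The second identity gives the homological equations
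\begin{equation}\label{hom}
(p+1)Z_{p+1}-[D,B_p]=F_p+\sum_{r=1}^p[Z_r,B_{p-r}],\qquad
[D,Z_{p+1}]=0,\quad\la B_p\ra=0 .
\end{equation}
An iterated commutator of $K_{q_1},\dots,K_{q_n}$ is an eigenvector of $[D,\cdot\,]$
with eigenvalue $q_1+\dots+q_n$. By induction \eqref{hom} has a unique solution, and
$Z_{p+1}$, $B_p$ are linear combinations of iterated commutators of $p+1$ operators
$K_q$, with coefficients independent of $L$. For instance $Z_1=K_0$ and
$Z_2=[K_1,K_{-1}]$. The coefficients of $A=WBW^{-1}$ and of $\D-D$ have the same
structure, because $(WXW^{-1})'=[A,WXW^{-1}]$ for constant $X$. Consequently:
\begin{equation}\label{stab}
\parbox{0.8\textwidth}{\it for $X=\D,A,Z$ and fixed $\ell$, each Taylor coefficient
of $X(\ep)^{(\ell)}$ at $0$ is independent of $L$ when $L$ is large.}
\end{equation}

\step{2. The Lax operator and its loss of memory}
Adjoin to $\Lambda$ auxiliary sites $a,b,\dots$, each carrying two fermion modes.
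Recall that an even operator commutes with every operator on a disjoint set of sites.
Let $\Pi_{ij}$ be the even unitary which exchanges the sites $i,j$ and fixes the
vacuum, and set
\[
\zeta_j:=(-1)^{n_j},\qquad d_j:=\tfrac12(1+\zeta_j),\qquad\text{so that}\qquad
\sum_{j\in\Lambda}d_j=2D-N+L .
\]
Shastry's Lax operator can be written as
\begin{equation}\label{lax}
\begin{gathered}
\Lx_{aj}(\theta):=R_{aj}(\mu)\,e^{i\theta d_a},\qquad \sinh2\mu=4\ep\sin\theta,\\
R_{aj}(\mu):=\Pi_{aj}\exp\big(i\arctan(\sinh\mu)\,k_{aj}\big).
\end{gathered}
\end{equation}
For real $\theta,\ep$ we take $\mu$ real. Then $\Lx_{aj}$ is even, unitary,
$2\pi$-periodic in $\theta$, and $\Lx_{aj}(0)=\Pi_{aj}$. Being real analytic, it
extends to an invertible holomorphic function on a complex neighbourhood of
$\R\times\R$. For real $\ep$ the extension satisfies
\begin{equation}\label{refl}
\Lx_{aj}(\theta)^*=\Lx_{aj}(\bar\theta)^{-1}.
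\end{equation}
Integrability enters only through the next lemma, due to Shastry \cite{Sh2}. It is
verified in the Appendix in the present notation.

\begin{lemma}\label{YB}
There is an even operator $\Rm(\theta,\theta')\in\Al_{\{a,b\}}$, holomorphic for
$(\theta,\theta',\ep)$ near $\R^3$ and invariant under the shift of
$(\theta,\theta')$ by $(2\pi,2\pi)$, such that $\Rm(\theta,\theta)=\Pi_{ab}$ and
\begin{equation}\label{RLL}
\Rm\,\Lx_{aj}(\theta)\Lx_{bj}(\theta')=\Lx_{bj}(\theta')\Lx_{aj}(\theta)\,\Rm .
\end{equation}
\end{lemma}

Given $n$ sites $1,\dots,n$, put $M_a:=\Lx_{an}\cdots\Lx_{a1}$. Since $\Lx_{aj}$
commutes with $\Lx_{bi}$ for $i\neq j$, \eqref{RLL} implies
\begin{equation}\label{RMM}
\Rm\,M_a(\theta)M_b(\theta')=M_b(\theta')M_a(\theta)\,\Rm .
\end{equation}
Let $X$ be an operator not involving the sites $1,\dots,n$. It may involve $a$ and
any finite number of further sites. Define
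\[
\Phi_n(X):=(1-E_a)\big(M_a^{-1}XM_a\big).
\]
The operator $E_aX$ commutes with $M_a$, so $\Phi_n(X)=\Phi_n((1-E_a)X)$. Therefore
\begin{equation}\label{comp}
\Phi_{n+n'}=\Phi_n\circ\Phi_{n'},
\end{equation}
where the last factor refers to the sites $n+1,\dots,n+n'$.

\begin{proposition}\label{forget}
There are $\eta,\kappa,C>0$ such that, for all $\theta\in\R$, $\ep\in\Omega$,
$n\geq0$ and all $X$ as above,
\begin{equation}\label{forg}
\|\Phi_n(X)\|\leq Ce^{-4\kappa n}\|X\|,\qquad\|\Lx_{aj}^{\pm1}\|\leq e^\kappa .
\end{equation}
\end{proposition}

\begin{proof}
Let first $\ep\in[-\ep_0,\ep_0]$. We begin with a bound on $\Phi_n$ for complex
$\theta$ which is independent of $n$. The operator
$S(\theta):=\Rm(\theta,\bar\theta)\Pi_{ab}$ equals $1$ for real $\theta$. By
periodicity and compactness there is $h>0$ such that, in the strip $|\im\theta|<h$,
the $\Lx_{aj}^{\pm1}$ are holomorphic, \eqref{RLL} holds with $\theta'=\bar\theta$,
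and $\|S-1\|\leq\frac12$. Put
\[
Q:=M_b(\bar\theta)M_a(\theta),
\]
where $b$ is a site not involved in $X$. By \eqref{refl},
$(Q^*)^{-1}=M_b(\theta)M_a(\bar\theta)$. Hence \eqref{RMM} with
$\theta'=\bar\theta$ reads $S(Q^*)^{-1}=QS$, that is
\[
QSQ^*=S .
\]
The same identity holds for $S_0:=\frac12(S+S^*)$, and $\frac12\leq S_0\leq\frac32$.
It follows that $\frac12QQ^*\leq QS_0Q^*\leq\frac32$, so $\|Q\|^2\leq3$. Likewise
$\|Q^{-1}\|^2\leq3$. As $X$ commutes with $M_b(\bar\theta)$, we have
$M_a^{-1}XM_a=Q^{-1}XQ$. Thus
\[
\|\Phi_n(X)\|\leq6\|X\|\qquad\text{for }|\im\theta|<h\text{ and all }n .
\]

Next, $\Phi_1$ vanishes at $\theta=0$, because $\Pi_{a1}X\Pi_{a1}$ does not involve
$a$. By \eqref{comp} the holomorphic function $\theta\mapsto\Phi_n(X)$ has a zero
of order at least $n$ at the origin. The map $\theta\mapsto\tanh(\pi\theta/4h)$
sends the strip conformally onto the unit disc, so the Schwarz lemma gives
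$\|\Phi_n(X)\|\leq6|\tanh(\pi\theta/4h)|^n\|X\|$. Using periodicity we obtain
\begin{equation}\label{schwarz}
\|\Phi_n(X)\|\leq6\big(\tanh(\pi^2/4h)\big)^n\|X\|,\qquad\theta\in\R .
\end{equation}

Now fix $n_0$ for which the factor in \eqref{schwarz} is at most $\frac14$, and
define $\kappa$ by $e^{-4\kappa n_0}=\frac12$. For $n=n_0$ the operators
$M_a^{\pm1}$ are norm continuous in $(\theta,\ep)$. Hence, if $\eta$ is small,
$\|\Phi_{n_0}(X)\|\leq\frac12\|X\|$ and $\|\Lx_{aj}^{\pm1}\|\leq e^\kappa$ for all
$\theta\in\R$, $\ep\in\Omega$ and all $X$. For $n<n_0$ we have
$\|\Phi_n(X)\|\le2e^{2\kappa n_0}\|X\|$, and \eqref{forg} follows from \eqref{comp}.
\end{proof}

\step{3. The transfer matrix and the period integral}
From now on $M_a=\Lx_{aL}\cdots\Lx_{a1}$. The partial supertrace and the transfer
matrix are
\[
\str_aX:=4E_a(\zeta_aX),\qquad T(\theta):=\str_aM_a(\theta)\in\Al_\Lambda .
\]
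We use the properties of $\str_a$ listed in Lemma \ref{str}. By cyclicity $T$ is
translation invariant. It commutes with $N$, since $M_a$ commutes with $N+n_a$.
For $\theta'$ close to $\theta$ the operator $\Rm$ is invertible, so \eqref{RMM}
and cyclicity give
\begin{equation}\label{TT}
T(\theta)T(\theta')=T(\theta')T(\theta).
\end{equation}
By analyticity \eqref{TT} holds for all real $\theta,\theta'$. A dot will denote
the derivative with respect to $\theta$.

\begin{proposition}\label{inv}
There are $L_0$ and $C$ such that, for $L\geq L_0$, $\theta\in\R$ and
$\ep\in\Omega$, the operator $T$ is invertible and $\|T^{-1}\dot T\|_\kappa\leq C$.
Moreover
\begin{equation}\label{values}
T^{-1}\dot T\big|_{\theta=0}=i\,(2H(\ep)-N+L),\qquad
T^{-1}\dot T\big|_{\ep=0}=i\,(2D-N+L).
\end{equation}
\end{proposition}

\begin{proof}
Let $T^\sharp:=\str_bM_b^{-1}$ and $X:=M_a^{-1}\Pi_{ab}M_a$. Since
$M_b=\Pi_{ab}M_a\Pi_{ab}$,
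\[
T^\sharp T=\str_a\str_b(M_b^{-1}M_a)=\str_a\str_b(\Pi_{ab}X).
\]
Insert $X=E_aX+\Phi_L(\Pi_{ab})$. As $\str_a\Pi_{ab}=\str_b\Pi_{ab}=1$, the first
term contributes
\[
\str_bE_aX=E_a\big(M_a^{-1}(\str_b\Pi_{ab})M_a\big)=1 .
\]
Thus $\|T^\sharp T-1\|\leq16Ce^{-4\kappa L}$ by \eqref{forg}. For large $L$ this is
at most $\frac12$. Then $T$ is invertible and
$\|T^{-1}\|\leq2\|T^\sharp\|\leq8e^{\kappa L}$.

Set $Y_0:=\Lx_{aL}^{-1}\dot\Lx_{aL}$ and
$Y_n:=\Lx_{a,L-n}^{-1}Y_{n-1}\Lx_{a,L-n}$ for $1\leq n\leq L-1$. These are even
operators, and $Y_n$ involves only $a$ and $L-n,\dots,L$. The Leibniz rule and
cyclicity give $\dot T=\sum_j\tau_j(\str_a(M_aY_{L-1}))$. Therefore
\begin{equation}\label{logder}
T^{-1}\dot T=\sum_{j\in\Lambda}\tau_j\Big(E_aY_{L-1}
+T^{-1}\str_a\big(M_a(1-E_a)Y_{L-1}\big)\Big).
\end{equation}
By \eqref{forg}, $\|(1-E_a)Y_n\|\leq Ce^{-4\kappa n}$. So the second term in the
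bracket has norm at most $Ce^{-2\kappa L}$, and we count it in \eqref{norm} as a
term of length $L$. The first one is the sum of $E_aY_0$ and of the differences
\[
E_aY_n-E_aY_{n-1}
=E_a\big(\Lx_{a,L-n}^{-1}\,[(1-E_a)Y_{n-1}]\,\Lx_{a,L-n}\big)\in\Al_{[L-n,L]},
\]
whose norms are at most $Ce^{-4\kappa n}$. This proves $\|T^{-1}\dot T\|_\kappa\leq C$.

At $\theta=0$ we have $\dot\mu=2\ep$, so $Y_0=i(d_a+2\ep k_{aL})$ and
$Y_1=i(d_{L-1}+2\ep k_{L-1,L})$. At $\ep=0$ we have $Y_0=id_a$ and $Y_1=id_{L-1}$.
In both cases $Y_1$ does not involve $a$. Hence $Y_{L-1}=Y_1$, and \eqref{logder}
reduces to \eqref{values}.
\end{proof}

\begin{proposition}\label{period}
For $L\geq L_0$ the projections $P_m$ are holomorphic in $\Omega$, and there
\begin{equation}\label{formula}
2\D(\ep)-N+L=\frac1{2\pi i}\int_0^{2\pi}T(\theta)^{-1}\dot T(\theta)\,d\theta .
\end{equation}
\end{proposition}

\begin{proof}
Call $G(\ep)$ the right hand side, and put $\widetilde\D:=\frac12(G+N-L)$. These
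operators are holomorphic in $\Omega$. By \eqref{TT} the operators
$T(\theta)^{-1}\dot T(\theta)$ commute with each other, so
$T(2\pi)=T(0)e^{2\pi iG}$. Since $T$ is periodic, $e^{2\pi iG}=1$. Also, $G$
commutes with $N$ and hence, by \eqref{values}, with $H(\ep)$. We conclude that
\[
e^{4\pi i\widetilde\D(\ep)}=1,\qquad[\widetilde\D(\ep),H(\ep)]=0,\qquad
\widetilde\D(0)=D .
\]
Thus $\widetilde\D$ is diagonalizable, with spectrum in $\frac12\Z$. Its eigenprojections
\[
\widetilde P_m(\ep)=\frac1{4\pi}\int_0^{4\pi}e^{is(\widetilde\D(\ep)-m)}\,ds,
\qquad m\in\tfrac12\Z,
\]
are holomorphic in $\Omega$ and commute with $H(\ep)$. For $\ep$ in a small disc
around $0$ they therefore commute with each $P_n(\ep)$. If $m\neq n$, the product
$\widetilde P_mP_n$ is a continuous family of projections vanishing at $\ep=0$, so
it vanishes in that disc. Hence $\widetilde P_m=P_m$ there for $m=0,\dots,L$, and
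the other $\widetilde P_m$ are zero. This gives the continuation of $P_m$ and the
equality $\widetilde\D=\D$.
\end{proof}

\step{4. The normalizing transformation}
{\bf Proof of Theorem \ref{main}.}
For $L\geq L_0$, Propositions \ref{inv} and \ref{period} show that the $P_m$ are
holomorphic and $\|\D\|_\kappa\leq C$ in $\Omega$. The finitely many $L<L_0$ are
included by Rellich's theorem, after decreasing $\eta$ and increasing $C$. The linear
equation \eqref{Kato} then has an invertible holomorphic solution in $\Omega$, which
is assertion 1.

Since $\ep_0$ is arbitrary and $\eta$ may be decreased, Cauchy's estimate turns any
such bound into a bound on the derivative. Thus $\|\D'\|_\kappa\leq C$ in $\Omega$.
As $\D$ is self-adjoint for real $\ep$, it follows that
$\|\D-\D^*\|_\kappa\leq C|\im\ep|$. From $\D'=[A,\D]$ we get
$P_m\D'P_n=(n-m)P_mAP_n$. Together with $P_mAP_m=0$ this yields
\begin{equation}\label{A}
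A=\frac1{2\pi i}\int_0^{2\pi}(s-\pi)\,e^{is\D}\,\D'\,e^{-is\D}\,ds,
\end{equation}
because $\frac1{2\pi i}\int_0^{2\pi}(s-\pi)e^{isq}ds$ equals $-1/q$ for
$q\in\Z\setminus\{0\}$, and $0$ for $q=0$. Formula \eqref{A} is a form of the
quasi-adiabatic generator of Hastings and Wen \cite{HW}, applied to $\D$ instead of
the Hamiltonian. For $\eta$ small, Lemma \ref{conj} applies to the constant
generators $is\D(\ep)$, $0\le s\le2\pi$. It gives $\|A\|_\kappa\leq C$ in $\Omega$,
with a smaller $\kappa$.

For real $\ep$ the operator $A$ is skew-adjoint. Arguing as before,
$V(s):=\ep A(s\ep)$ satisfies $\|V(s)\|_\kappa\leq C$ and
$\|V(s)+V(s)^*\|_\kappa\leq C|\im\ep|$ for $0\leq s\leq1$. It generates
$s\mapsto W(s\ep)$. After decreasing $\eta$ once more, Lemma \ref{conj} gives
\[
\|Z(\ep)\|_{\kappa/128}\leq C\|H(\ep)\|_\kappa\leq C .
\]
This proves \eqref{bound}. The bound on $Z_p$ is Cauchy's estimate.

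Finally let $X\in\TI$ be decomposed as in \eqref{norm}, and $1\le\ell\leq L/2$. Only
terms whose arc contains both $1$ and $\ell$ contribute to $X^{(\ell)}$. Such an arc
has length $m\geq\ell$, and there are at most $m$ of each length. Hence
$\|X^{(\ell)}\|\leq4\sum_{m\geq\ell}m\|x_m\|$, and so
$\|X^{(\ell)}\|\leq Ce^{-\kappa\ell/2}\|X\|_\kappa$. The last bound is obvious for
$\ell=0$. Assertion 3 now follows from \eqref{bound}, \eqref{stab} and Vitali's
theorem. \qed

\medskip\noindent
{\bf Proof of Theorem \ref{mott}.}
The unitary $W=W(\ep)$ commutes with $N$. The vector $W^{-1}\psi$ thus has $L$
particles and no doubly occupied site, so every site is singly occupied in it. The
self-adjoint operators $\tilde n_j:=Wn_jW^{-1}$ therefore satisfy
$\tilde n_j\psi=\psi$, and $\sum_j\tilde n_j=N$. Let $r:=\dist(x,y)$ and
$J:=\{j:\dist(j,y)<r/2\}$. Then
\begin{align*}
0&=\sum_{j\in J}\la\psi,[\tilde n_j,XY]\psi\ra\\
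&=q\la\psi,XY\psi\ra+\sum_{j\in J}\la\psi,[\tilde n_j,X]Y\psi\ra
-\sum_{j\notin J}\la\psi,X[\tilde n_j,Y]\psi\ra .
\end{align*}
By \eqref{bound} and Lemma \ref{LR},
$\|[\tilde n_j,X]\|\leq C\|X\|e^{-\kappa\dist(j,x)/2}$, and similarly for $Y$. In both
sums the relevant distance is at least $r/2$. This gives \eqref{decay} with
$\gamma=\kappa/4$.

For the last assertion we use Lieb's theorem (\cite{Li}, Theorem 2): on a connected
bipartite lattice with two sublattices of equal size, real hopping and $U>0$, the
ground state at half filling is unique. So for even $L$ the lowest eigenvalue of
$H(\ep)$ in the sector $N=L$ is simple for all real $\ep\neq0$. Its eigenvector is
then an eigenvector of $\D(\ep)$. The corresponding eigenvalue is an integer, is
continuous in $\ep\ne0$, and vanishes for small $|\ep|$. Hence it vanishes for all
$\ep\neq0$. \qed

\step{5. Auxiliary results}
\vspace{-\baselineskip}
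\begin{lemma}\label{str}
The partial supertrace has the following properties.
\begin{enumerate}
\item $\|\str_aX\|\leq4\|X\|$, and $\str_a(YXY')=Y(\str_aX)Y'$ if $Y,Y'$ do not
involve $a$. The map $\str_a$ commutes with $E_b$ and $\str_b$.
\item $\str_a\Pi_{ab}=1$.
\item (Cyclicity.) If $X,Y$ are even and have no site in common except $a$, then
$\str_a(XY)=\str_a(YX)$. If they have no site in common except $a,b$, the same
holds for $\str_a\str_b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion 1 holds because the $E_j$ are commuting conditional expectations and
$\zeta_a$ is even. For 2, write
\[
\zeta_a\Pi_{ab}=\prod_\sigma(1-2n_{a\sigma})
\big(1-(c^*_{a\sigma}-c^*_{b\sigma})(c_{a\sigma}-c_{b\sigma})\big).
\]
The two factors involve different modes, and $E_a$ maps each of them to $\frac12$.
For 3 it suffices to take $X=xX'$, $Y=yY'$, where $x,y$ are Majorana monomials on the
common sites and $X',Y'$ are monomials on the remaining, disjoint, sets. Then $x$ and
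$X'$ have the same parity, and so have $y$ and $Y'$. If $x$ and $y$ have different
parities, both supertraces vanish. If both are even, the claim is the cyclicity of
the trace. If both are odd, then $XY=-xyX'Y'$, $YX=yxX'Y'$ and $\str(yx)=-\str(xy)$.
\end{proof}

In the last two lemmas $V:[0,1]\to\TI$ is continuous, $\|V(s)\|_\kappa\leq v$, and
$\U$ solves $d\,\U/ds=V\U$, $\U(0)=1$. We denote by $\alpha$ the conjugation by
$\U(s)$ or by $\U(s)^{-1}$, for any $s\in[0,1]$. Constants depend only on $\kappa$
and $v$. The first lemma is the Lieb--Robinson bound \cite{LR} (see \cite{NSY} for
fermions), whose usual proof we adapt to the norm \eqref{norm}.

\begin{lemma}\label{LR}
Let $V$ be skew-adjoint. If $I$ is an arc, $X\in\Al_I$ is even and $Y\in\Al_J$, then
\begin{equation}\label{lr}
\|[\alpha(X),Y]\|\leq C|I|\,e^{-\kappa\dist(I,J)/2}\|X\|\,\|Y\| .
\end{equation}
Moreover $\|\alpha(X)\|_{\kappa/8}\leq C\|X\|_\kappa$ for all $X\in\TI$.
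\end{lemma}

\begin{proof}
By reversing time it suffices to treat $\alpha(X)=\U(s)^{-1}X\U(s)$. By approximation
we may take $V$ piecewise constant. Write $V=\sum_{I'}v_{I'}$ as in \eqref{norm},
with skew-adjoint terms and weighted sum at most $2v$. The arcs $I'$ are labelled by
origin and length, so that each site lies in $\ell$ arcs of length $\ell$. Let
$g_I(s)$ be the supremum of $\|[\U(s)^{-1}X\U(s),Y]\|$ over the even $X\in\Al_I$ of
norm $1$. Differentiate the commutator and use the Jacobi identity. One of the two
resulting terms preserves the norm, and the other gives
\[
g_I(s)\leq g_I(0)+2\int_0^s\sum_{I'\cap I\neq\emptyset}\|v_{I'}(s')\|\,g_{I'}(s')\,ds' .
\]
Put $w_I:=\sum_{j\in I}e^{-\kappa\dist(j,J)/2}$. Then $g_I(0)\leq2\|Y\|w_I$ and
\[
\sum_{I'\cap I\neq\emptyset}\|v_{I'}\|w_{I'}\leq
\sum_{j\in I}e^{-\kappa\dist(j,J)/2}\sum_{I'\ni j}|I'|e^{\kappa|I'|/2}\|v_{I'}\|
\leq Cw_I .
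\]
Gronwall's inequality for $\max_Ig_I/w_I$ gives \eqref{lr}.

Let $I_r$ be the set of sites at distance at most $r$ from $I$, and let $X_r$ be the
conditional expectation of $\alpha(X)$ onto $\Al_{I_r}$. Since $\alpha(X)$ is even,
$X_r$ is the average of $u\alpha(X)u^*$ over the Majorana monomials $u$ on the
complement of $I_r$. So $\|\alpha(X)-X_r\|\leq C|I|e^{-\kappa r/2}\|X\|$ by
\eqref{lr}. In the finite sum $\alpha(X)=X_0+\sum_{r\geq1}(X_r-X_{r-1})$ the $r$-th
term lives on an arc of at most $|I|+2r$ sites, and
\[
\sum_{r\geq0}|I|\,e^{-\kappa r/2}e^{\kappa(|I|+2r)/8}\leq Ce^{\kappa|I|}.
\]
Apply this to each $x_\ell$ in \eqref{norm}. Since $\alpha$ commutes with
translations, the second assertion follows.
\end{proof}

\begin{lemma}\label{conj}
There are $\delta,C>0$ such that, if $\|V(s)+V(s)^*\|_\kappa\leq\delta$ for all $s$,
then $\|\alpha(X)\|_{\kappa/128}\leq C\|X\|_\kappa$ for all $X\in\TI$.
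\end{lemma}

\begin{proof}
Two arcs of lengths $\ell,\ell'$ meet in at most $\ell+\ell'$ relative positions,
and their union is then an arc of at most $\ell+\ell'$ sites. As
$\ell+\ell'\leq e^{\xi(\ell+\ell')}/(e\xi)$, we have
\[
\|[X,Y]\|_\lambda\leq\frac2{e\xi}\|X\|_{\lambda+\xi}\|Y\|_{\lambda+\xi},
\qquad\lambda,\xi>0 .
\]
Use this $n$ times, with $\xi=\lambda/n$, in the $n$-th term of the Dyson series of
$\alpha(X)$. Since $(n/e)^n\leq n!$, that term has $\lambda$-norm at most
$(2\lambda^{-1}\sup_s\|V\|_{2\lambda})^n\|X\|_{2\lambda}$. Hence, for any generator,
\begin{equation}\label{small}
\sup_s\|V(s)\|_{2\lambda}\leq\lambda/4\quad\Longrightarrow\quad
\|\alpha(X)\|_\lambda\leq2\|X\|_{2\lambda}.
\end{equation}
Now write $\U=\U_0\U_1$, where $\U_0$ is generated by $\frac12(V-V^*)$. The generator
of $\U_1$ is $\frac12\U_0^{-1}(V+V^*)\U_0$. By Lemma \ref{LR} its $\kappa/8$-norm is
at most $C\delta$, and we choose $\delta$ so that $C\delta\leq\kappa/512$. To estimate
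$\U^{-1}X\U$, apply Lemma \ref{LR} to $\U_0$ and then \eqref{small}, with
$\lambda=\kappa/16$, to $\U_1$. To estimate $\U X\U^{-1}$, apply first \eqref{small}
with the same $\lambda$, and then Lemma \ref{LR} with $\kappa/16$ in place of $\kappa$.
\end{proof}

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}\setcounter{equation}{0}

We check Lemma \ref{YB} by Shastry's method of decorated star-triangle relations
\cite{Sh2} (see also \cite{EFGKK}, Ch.~12). By analyticity it is enough to consider
real parameters. Let $\mu,\nu$ correspond to $\theta,\theta'$ in \eqref{lax}, and put
$\phi:=\theta/2$, $\chi:=\theta'/2$, $R^\pm:=R_{ab}(\mu\pm\nu)$. We claim that one can take
\begin{gather*}
\Rm:=\beta_-R^-+\beta_+R^+\zeta_a,\\
\beta_-:=\cos(\phi-\chi)\cosh(\mu-\nu),\qquad\beta_+:=i\sin(\phi-\chi)\cosh(\mu+\nu).
\end{gather*}
Only \eqref{RLL} requires a proof.

The operator $R_{ab}(\mu)$ is the second quantization, for both spins, of the matrix
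$\left(\begin{smallmatrix}i\tanh\mu&\sech\mu\\ \sech\mu&i\tanh\mu\end{smallmatrix}\right)$,
whose determinant is $-1$. Explicitly,
\begin{equation}\label{expl}
R_{ab}(\mu)=\prod_\sigma\big(u_\sigma+i\tanh\mu\,(1-u_\sigma^2)+\sech\mu\;k_\sigma\big),
\end{equation}
where $u_\sigma:=1-n_{a\sigma}-n_{b\sigma}$ and
$k_\sigma:=c^*_{a\sigma}c_{b\sigma}+c^*_{b\sigma}c_{a\sigma}$. In particular
\begin{equation}\label{flip}
R_{ab}(-\mu)=\zeta_aR_{ab}(\mu)\zeta_b=\zeta_bR_{ab}(\mu)\zeta_a .
\end{equation}
Set $X:=R_{aj}(\mu)R_{bj}(\nu)$ and $Y:=R_{bj}(\nu)R_{aj}(\mu)$. Then
\begin{equation}\label{two}
R^-X=YR^-,\qquad R^+\zeta_aX=Y\zeta_aR^+ .
\end{equation}
Indeed, second quantization is multiplicative, so the first relation is an identity
between two $3\times3$ matrices, each the transpose of the other. With $\xi:=\mu-\nu$,
the three conditions to be checked are the addition formulas
\begin{gather*}
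\tanh\mu-\tanh\nu=\frac{\sinh\xi}{\cosh\mu\cosh\nu},\qquad
\tanh\mu-\tanh\xi=\frac{\sinh\nu}{\cosh\mu\cosh\xi},\\
1+\tanh\xi\tanh\nu=\frac{\cosh\mu}{\cosh\xi\cosh\nu}.
\end{gather*}
Replacing $\nu$ by $-\nu$ in the first relation and using \eqref{flip}, we find
$R^+\zeta_bX\zeta_j=\zeta_jY\zeta_bR^+$. The total parity $\zeta_a\zeta_b\zeta_j$
commutes with all the factors, so $\zeta_j$ may be replaced here by $\zeta_a\zeta_b$.
Now multiply on the left and on the right by $\zeta_a\zeta_b$, which commutes with
$R^+$. This gives the second relation.

Let $g:=e^{i\phi\zeta_a+i\chi\zeta_b}$. Up to the same scalar factor,
$\Lx_{aj}(\theta)\Lx_{bj}(\theta')$ equals $Xg$ and
$\Lx_{bj}(\theta')\Lx_{aj}(\theta)$ equals $Yg$. By \eqref{two}, \eqref{RLL} thus
reduces to
\begin{equation}\label{red}
(\beta_-R^-+\beta_+\zeta_aR^+)\,g=g\,(\beta_-R^-+\beta_+R^+\zeta_a).
\end{equation}
Each $R^\pm$ is the sum of a part commuting with $\zeta_a$ and $\zeta_b$, which
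satisfies \eqref{red} trivially, and of a part $R^\pm_o$ anticommuting with both. On
the subspace $\zeta_a\zeta_b=\varsigma$, $\varsigma=\pm1$, what remains of
\eqref{red} is
\begin{equation}\label{cond}
i\beta_-\sin(\phi+\varsigma\chi)\,R_o^-=\beta_+\cos(\phi+\varsigma\chi)\,R_o^+ .
\end{equation}
The anticommuting part of \eqref{expl} consists of the terms containing exactly one
$k_\sigma$. It is a fixed operator times $\sech\mu$ if $\varsigma=-1$, and a fixed
operator times $\tanh\mu\sech\mu$ if $\varsigma=1$. For $\varsigma=-1$, \eqref{cond}
therefore holds by the choice of $\beta_\pm$. For $\varsigma=1$ it becomes
\[
\cos(\phi-\chi)\sin(\phi+\chi)\tanh(\mu-\nu)=\sin(\phi-\chi)\cos(\phi+\chi)\tanh(\mu+\nu),
\]
that is
\[
(\sin\theta+\sin\theta')(\sinh2\mu-\sinh2\nu)=(\sin\theta-\sin\theta')(\sinh2\mu+\sinh2\nu).
\]
This is true because $\sinh2\mu=4\ep\sin\theta$ and $\sinh2\nu=4\ep\sin\theta'$. \qed

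\end{document}
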